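# THE LEVI PROBLEM FOR BANACH MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $M$ be a separable complex manifold modelled on a Banach space with the bounded approximation property. We show that $M$ embeds as a closed split submanifold of a Banach space with a Schauder basis if and only if plurisubharmonic domination is possible in $M$ and $M$ carries a strictly plurisubharmonic function. A Hilbert manifold embeds in $\ell_2$ if and only if it carries one function that is strongly plurisubharmonic, with uniform bounds on each of its sublevel sets. No global holomorphic function is assumed to exist. As an application, every separable real analytic manifold modelled on a space with the bounded approximation property has arbitrarily small Stein complexifications, embeds real analytically, and has no higher cohomology with values in real analytic Banach vector bundles.

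## 1. INTRODUCTION.

A complex manifold given by an atlas may have no holomorphic functions besides the constants. In finite dimensions the decisive criterion for having many is Grauert's solution [G] of the Levi problem: a manifold with a strongly plurisubharmonic (psh) exhaustion function is Stein, hence a closed submanifold of a Euclidean space. Applied to a thin tube in a complexification, the same theorem embeds every real analytic manifold.

Stein theory in infinite dimensions has so far started from an ambient linear space. The Levi problem was solved for domains in, or spread over, a space with a Schauder basis [GK, Sc]. Pseudoconvex domains were embedded by Zerhusen [Z], and vanishing theorems were proved for them and their split submanifolds [L2, LP, P2]. Patyi and Simon [PS] deduced the real analytic counterparts for submanifolds of spaces with an unconditional basis. They pointed out that the embedding problem for abstract real analytic manifolds was open even for Hilbert manifolds.

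Patyi [P3] calls a complex manifold *Stein* if it satisfies four axioms, which he proves equivalent to being a closed split submanifold of a separable Banach space. The axioms postulate a rich supply of global holomorphic maps, and he raises the possibility of replacing the first by a plurisubharmonic one. Here we prove the analog of Grauert's theorem itself, in which all the hypotheses are plurisubharmonic.

Manifolds are separable and metrizable throughout. Following Lempert [L3], *psh domination is possible* in $M$ if every function $M\to\mathbb R$ that is locally bounded above has a continuous psh majorant. In finite dimensions this says that $M$ has a continuous psh exhaustion.

**Theorem 1.1.** *For a complex Hilbert manifold $M$ the following are equivalent.*

(a) *$M$ is biholomorphic to a closed complex submanifold of $\ell_2$.*

(b) *Psh domination is possible in $M$, and $M$ carries a $C^2$ function whose Levi form at each point is the square of an equivalent norm on the tangent space.*

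(c) *There are a continuous Hermitian metric on $M$ and a function $\rho:M\to[0,\infty)$ as follows. For each $k$ there is an $r>0$ such that every point $a$ with $\rho(a)\le k$ is the center of a chart $z_a$ onto the ball of radius $r$, in which the lengths of tangent vectors are within a factor $2$ of the flat ones, $\rho$ is $1/r$-Lipschitz, and $\rho-r\|z_a\|^2$ is psh.*

Condition (c) is Grauert's hypothesis with the compactness of sublevel sets replaced by uniformity.

For a Banach space $X$, call $\mathcal N\subset X^*$ *norming* if $\sup_{\lambda\in\mathcal N}|\lambda(\cdot)|$ is an equivalent norm on $X$. Call a locally Lipschitz function $\sigma$ on a manifold modelled on $X$ *strictly psh* if each point has a chart $z:W\to X$ and a norming set $\mathcal N$ such that for every $\lambda\in\mathcal N$ there is an $\varepsilon>0$ with $\sigma-\varepsilon|\lambda z|^2$ psh on $W$.

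**Theorem 1.2.** *For a complex manifold $M$ modelled on a Banach space with the bounded approximation property the following are equivalent.*

(a) *$M$ is Stein.*

(b) *Psh domination is possible in $M$, and $M$ carries a strictly psh function.*

(c) *$M$ is biholomorphic to a closed split submanifold of a Banach space with a Schauder basis.*

The examples $\ell_2\setminus\{0\}$ and $\ell_2\times\mathbb P_1$ show that both halves of (b) are needed.

**Theorem 1.3.** *Let $M$ be a real analytic manifold modelled on a real Banach space $X_0$ with the bounded approximation property (e.g., $c_0$, $\ell_1$, $L_1$, $C^k[0,1]$, or $\ell_2$).*

(a) *$M$ has a basis of Stein open neighborhoods in its complexification.*

(b) *$M$ is bi-real analytic to a closed split real analytic submanifold of a Banach space with a Schauder basis. This space can be taken to be $\ell_2$ if $X_0$ is a Hilbert space.*

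(c) *$H^q(M,\mathcal A^E)=0$ for all $q\ge1$, where $\mathcal A^E$ is the sheaf of real analytic sections of any real analytic Banach vector bundle $E\to M$.*

Neither classical proof of Grauert's theorem is available. Restriction maps are not compact, and the $\bar\partial$-equation with $C^1$ data is not even locally solvable on $\ell_2$ (Coeuré's example, see [L1]). We proceed as follows.

In §3 we construct gauges $D_m$ that behave in all charts at once like the distance to a finite dimensional subspace. On the thin sets that they define, Cousin problems are locally solvable after a shrinking that does not depend on $m$. In §4 bumps more than recover this loss, and a high power of a weight turns the gain into a contraction, which takes the place of compactness. The embedding is built in §5. In §§6–8 we check the hypotheses of this construction in the three settings above, and §9 gives applications.

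The bumps go back to Grauert [G] and Andreotti–Grauert [AG], and the exhaustion by thin sets to Gruman–Kiselman [GK] and Lempert [L2, L3]. Gluing by maxima is Richberg's [R], and §5 follows the pattern of Kodaira's embedding by peak sections. The nested subspaces of §3 are akin to quasicentral approximate units [Ar]. For working on finite unions of balls in the absence of smooth bump functions, compare Atkin [At].

## 2. BACKGROUND.

In this section we fix conventions and quote the results on which the proofs rest. See [M] for complex analysis in Banach spaces and [PS, §2] for manifolds and split submanifolds.

Let $X$ be a separable complex Banach space with the bounded approximation property. By [JRZ] there is a $\Lambda\ge1$ such that for each finite dimensional $E\subset X$ some finite rank operator $P$ on $X$ satisfies
$$\|x-Px\|\le\Lambda\operatorname{dist}(x,E),\qquad x\in X.\tag{2.1}$$
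Every such $X$ is complemented in a space with a Schauder basis [Pe, JRZ].

**Theorem 2.1.** *Let $D\subset\mathbb C^n$ be pseudoconvex open, and $Y$ a Banach space with a Schauder basis.*

(a) (Bungart [Bu]) *$H^1(D,\mathcal O^Z)=0$ for every Banach space $Z$.*

(b) (Bremermann [Br]; see also [De, Prop. 3.1]) *If $u$ is continuous and psh on $D$, and $K\subset D$ is compact, then there are an integer $\nu\ge1$ and a holomorphic $g:D\to\mathbb C^s$ with $|\nu^{-1}\log\|g\|-u|\le1$ on $K$.*

(c) (Lempert [L3], Patyi [P2]) *Psh domination is possible in every pseudoconvex open subset of $Y$.*

(d) ([LP], [P1, §11], combined with (c)) *If $M\subset Y$ is a closed split complex submanifold, then $H^q(M,\mathcal O^E)=0$ for $q\ge1$ and every holomorphic Banach vector bundle $E\to M$.*

(e) ([PS, Thm. 3.2]) *Every paracompact real analytic Banach manifold is a maximally real, real analytic submanifold of a paracompact complex Banach manifold.*

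Let $M$ be modelled on $X$. Fix a continuous Finsler metric on $M$, and let $d$ be the minimum of $1$ and the path distance. A *uniform neighborhood* of $A\subset M$ is a set $\{d(\cdot,A)<\delta\}$. A *coordinate ball* is a bi-Lipschitz chart $z:W\to X$ onto a ball. Every point has arbitrarily small ones.

For a bi-Lipschitz chart $z:U\to X$ we write $A\Subset U$ if $A$ has positive distance from $M\setminus U$ and $z(A)$ has positive distance from $X\setminus z(U)$. No compactness is implied. We put $t^+=\max(t,0)$.

Two remarks will be used repeatedly. First, a bounded function with bounded local Lipschitz constants on a uniform neighborhood of $A$ is Lipschitz on $A$.

The second is *gluing*. Let $u_j$ be psh on open sets $O_j$, and let $K_j\subset O_j$ form a locally finite closed covering. Suppose that for each $x\in O_j\setminus K_j$ there is an $i$ with $x\in K_i$ and $u_j(x)\le u_i(x)$. Then $u(x)=\max\{u_j(x):x\in O_j\}$ is psh, because near any $x_0$ it is the maximum of the finitely many $u_j$ with $x_0\in K_j$.

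## 3. LEVI EXHAUSTIONS.

In this section we isolate the hypothesis common to our three theorems, and construct bumps and gauges from it.

Let $N\subset M$ be open, $\rho:N\to[0,\infty)$ continuous, and $N_k=\{\rho<k\}$. A function on $N$ is *tame* if it is bounded and Lipschitz on each $N_k$. We call $\rho$ a *Levi exhaustion* of $N$ if it is psh and the following hold for every $k\ge1$.

**(L1)** Some uniform neighborhood of $N_k$ in $M$ lies in $N$, and $\rho$ is bounded and Lipschitz on it.

**(L2)** There are finitely many Lipschitz functions $\theta_i:N_k\to[0,1]$ with $\max_i\theta_i=1$, coordinate balls $W_i\subset M$ with $\{\theta_i>0\}\Subset W_i$, and a tame psh function $q$ on $N$ such that each $q+\theta_i$ is psh on $N_k$.

**Theorem 3.1.** *If $N$ has a Levi exhaustion, then $N$ is biholomorphic to a closed split submanifold of a Banach space with a Schauder basis. This space can be taken to be $\ell_2$ if $X$ is a Hilbert space.*

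We fix a Levi exhaustion $\rho$ of $N$ until the end of §5, where Theorem 3.1 is proved.

**Proposition 3.2.** *There are charts $z_j:U_j\to X$, closed sets $K_j$ with uniform neighborhoods $S_j\Subset U_j$, and tame functions $\chi_j,p_j\ge0$, $j\ge1$, with the following properties.*

(a) *Each $U_j$ lies in some $N_k$, and $z_j$ is bi-Lipschitz onto a pseudoconvex open subset of the unit ball.*

(b) *$\chi_j=0$ off $K_j$, $\max_j\chi_j\ge1$, and $p_j+t\chi_j$ is psh for $|t|\le1$.*

(c) *For each $k$, all but finitely many $S_j$ miss $N_k$, and all but finitely many $p_j$ vanish on $N_k$.*

*Proof.* Let $k\ge0$, and let $\theta,W,q$ be among the data of (L2) for $N_{k+2}$. Put $\chi=2(\theta-|\rho-k|)^+$, extended by zero, and let $K=\operatorname{supp}\chi$ and $U=W\cap N_{k+2}$. Rescale the chart to map into the unit ball.

By (L1), $\rho$ is psh near the closure of $U$, so $U$ is pseudoconvex in the chart. Also by (L1), $K$ has a uniform neighborhood $S\Subset U$ on which $|\rho-k|<3/2$.

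The function $q'=2(q+\rho+|\rho-k|)$ is tame and psh. So is $q'+\chi$, which equals $\max(q',2(q+\theta+\rho))$ on $N_{k+2}$. Hence, with $p^0=2q'+\chi$, the function
$$p^0+t\chi=(1-t)q'+(1+t)(q'+\chi)$$
is psh for $|t|\le1$. Take $C>\sup_{N_{k+2}}|p^0|$ and $p=(p^0+C(\rho-k+2))^+$. Then $p>0$ on $K$, so $p+t\chi$ is psh, and $p=0$ where $\rho\le k-3$.

Each $k$ contributes finitely many such data, and we enumerate them all. Since $\chi\ge1$ where $\theta=1$ and $|\rho-k|\le1/2$, Proposition 3.2 follows. ∎

A *weight* is a sum $w=\sum t_j\chi_j$ with given real coefficients. Weights are tame. Write $w\prec w'=\sum t'_j\chi_j$ if $|t_j|\le t'_j$ for all $j$. Then $p(w')=\sum t_j'p_j\ge0$ is tame, and
$$p(w')+w\ \text{ is psh for all }w\prec w'.\tag{3.1}$$

**Proposition 3.3.** *For $m\ge0$ there are functions $D_m$ on $N$, finite dimensional subspaces $E_j^m\subset X$, and holomorphic maps $\xi_{jm}$ from $U_j$ to separable Banach spaces (Hilbert spaces if $X$ is one) with the following properties.*

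(a) *On each $N_k$ the $D_m$ have a common bound and a common Lipschitz constant. There is a tame psh $\varphi_0\ge0$ such that all $\log D_m+\varphi_0$ are psh.*

(b) *$D_m\ge2^{-m}$, $D_m/2\le D_{m+1}\le D_m$, and $D_m\to0$ pointwise.*

(c) *On $S_j$ we have $\operatorname{dist}(z_j,E_j^m)\le\|\xi_{jm}\|\le D_m\le C_j\|\xi_{jm}\|$, with $C_j\ge1$ independent of $m$.*

*Proof.* Each $S_j$ meets only finitely many $S_i$. Put $E_j^0=0$, and suppose that all $E_i^l$ have been chosen for some $l$. The set $z_j(U_j\cap z_i^{-1}E_i^l)$ is totally bounded, being a Lipschitz image of a bounded finite dimensional set. Choose $E_j^{l+1}\supset E_j^l$ to contain a finite $4^{-l}$-net of this set for each $i$ with $S_i\cap S_j\neq\emptyset$. Let it also contain the first $l$ terms of a fixed dense sequence in $X$.

Put $e_j^l=\operatorname{dist}(z_j,E_j^l)\le1$. There are constants $C_{ij}$, independent of $l$, with
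$$e_j^{l+1}\le C_{ij}e_i^l+4^{-l}\quad\text{on }S_i\cap S_j.\tag{3.2}$$
Indeed, suppose that $e_i^l(x)$ is below a threshold depending only on $i,j$. Then a point of $E_i^l$ nearest to $z_i(x)$ has the form $z_i(y)$ with $y\in U_i\cap U_j$, and (3.2) follows because the charts are bi-Lipschitz. Above the threshold (3.2) is trivial.

Define, with values in the $\ell_2$-sum of $\mathbb C$ and the quotients $X/E_j^l$,
$$\xi_{jm}=\bigl(2^{-m},\ (2^{l-m}z_j\bmod E_j^l)_{0\le l\le m}\bigr),\qquad
\|\xi_{jm}\|^2=4^{-m}+\sum_{l=0}^m4^{l-m}(e_j^l)^2 .$$
The norm $\|\xi_{jm}\|$ is $2$-Lipschitz in $z_j$, tends to $0$ pointwise, and has a psh logarithm.

Since $1\ge e_j^0\ge e_j^1\ge\cdots$, we have $\|\xi_{jm}\|^2\ge\frac43(e_j^m)^2$. Together with $\|\xi_{j,m+1}\|^2=\frac14\|\xi_{jm}\|^2+(e_j^{m+1})^2$ this gives
$$\tfrac12\|\xi_{jm}\|\le\|\xi_{j,m+1}\|\le\|\xi_{jm}\|.$$
The shift of $l$ in (3.2) costs only a factor $2$, and Minkowski's inequality yields
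$$\|\xi_{jm}\|\le(2C_{ij}+5)\|\xi_{im}\|\quad\text{on }S_i\cap S_j.\tag{3.3}$$

Choose $B_i$ with $e^{B_i}\ge2C_{ij}+5$ for all $j$ such that $S_j$ meets $S_i$, and put
$$D_m(x)=\max\{\|\xi_{jm}(x)\|e^{B_j\chi_j(x)}:x\in S_j\},\qquad\varphi_0=p\Bigl(\sum B_j\chi_j\Bigr).$$
At a point of $S_j\setminus K_j$, (3.3) shows that the $j$th term is dominated by any term with $\chi_i\ge1$. Thus gluing and (3.1) give (a). Parts (b) and (c) follow from the properties of $\xi_{jm}$ just listed. ∎

## 4. THE COUSIN PROBLEM.

In this section we solve Cousin problems with bounds on thin sets, and derive a Runge theorem.

Cochains and cocycles are holomorphic and take values in Banach spaces. We write $(\delta g)_{\alpha\beta}=g_\alpha-g_\beta$, and $\|\cdot\|_\infty$ for the supremum over all points and indices.

**Proposition 4.1.** *Let $G$ be a bounded pseudoconvex open subset of a Banach space $Y$, with an open covering $(V_\alpha)$ such that every ball in $G$ of radius at most $r_0$ lies in some $V_\alpha$. Put $r(y)=\min(r_0,\operatorname{dist}(y,Y\setminus G))$. Let $P$ be a finite rank operator on $Y$, $\varepsilon>0$, and $G'\subset G$ an open set on which*
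$$r(Py)\ge\max(\varepsilon,4\|y-Py\|).$$
*Then there is a $C$ such that every bounded cocycle $f$ on $G$, with values in any Banach space $Z$, equals $\delta g$ on $G'$ with $\|g\|_\infty\le C\|f\|_\infty$.*

*Proof.* Let $T=G\cap PY$. As $-\log r$ is psh, the finite dimensional set $\tilde T=\{(t,s)\in T\times\mathbb C:|s|<r(t)/2\}$ is pseudoconvex. Cover $T$ by open sets $\omega_\mu$ so small that all the balls $B(t,r(t)/2)$, $t\in\omega_\mu$, lie in one $V_{\alpha(\mu)}$. The formula
$$F_{\mu\nu}(t,s)(u)=f_{\alpha(\mu)\alpha(\nu)}(t+su),\qquad\|u\|<1,$$
defines a cocycle on $\tilde T$ with values in the Banach space of bounded holomorphic maps from the unit ball of $Y$ to $Z$. By Theorem 2.1(a), $F_{\mu\nu}=F_\mu-F_\nu$.

For $\|y\|<r(t)/2$ let $H_\mu(t,y)$ be the constant term in the Laurent series of $s\mapsto F_\mu(t,s)(y/s)$ on $\|y\|<|s|<r(t)/2$. It is holomorphic, and $H_\mu-H_\nu=f_{\alpha(\mu)\alpha(\nu)}(t+y)$. Hence
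$$g_\alpha(y)=f_{\alpha\,\alpha(\mu)}(y)+H_\mu(Py,y-Py),\qquad y\in G'\cap V_\alpha,\ Py\in\omega_\mu,$$
is independent of $\mu$, and $\delta g=f$.

The set $\{t\in T:r(t)\ge\varepsilon\}$ is a finite union of compact subsets of the $\omega_\mu$. Computing $H_\mu$ on the circles $|s|=r(t)/3$ therefore shows that $g$ is bounded.

If no uniform $C$ existed, there would be cocycles $f^n$ of norm $1$, with values in spaces $Z_n$, having no solution of norm at most $n$. The cocycle $(f^n)_n$, with values in the $\ell_\infty$-sum of the $Z_n$, would then have no bounded solution. This contradiction proves Proposition 4.1. ∎

We now make a series of choices, **none of which depends on $m$**. We identify $U_j$ with $z_j(U_j)$, and give $X\times\mathbb C^2$ the maximum norm.

For $a\in N$ choose a $d$-ball $V_a\subset N$ about $a$ such that $V_a\subset S_j$ whenever $V_a$ meets $K_j$. By (L1) and Proposition 3.2(c) the radii can be taken bounded below on each $N_k$. Cover $N\times\mathbb C$ by the sets
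$$V_\alpha=V_a\times\{|\zeta-b|<1/8\},\qquad\alpha=(a,b)\in N\times\mathbb C,$$
and cover $N\times\mathbb C^2$ by the $V_\alpha\times\mathbb C$. All cochains below refer to the traces of these coverings. We say that $\alpha$ *touches* $K_j$ if $V_a$ meets $K_j$. Choose $r_j>0$ so that every ball of radius at most $r_j$ in $U_j\times\mathbb C^2$ lies in some $V_\alpha\times\mathbb C$.

Let $\Gamma_j$ be a common Lipschitz constant of the $D_m$ in the chart $U_j$. Define
$$L_j=2+\log(1+5\Lambda\Gamma_j),\qquad\ell_j=L_j\sum_{i:\,K_i\cap S_j\ne\emptyset}\chi_i,\qquad\ell=\sum_j\ell_j,$$
$$A_j=10+\log C_j+2\sup_{S_j}\ell,\qquad w^*=2\ell+\sum_jA_j\chi_j .$$
Each $\chi_i$ occurs in only finitely many $\ell_j$, so $\ell$ and $w^*$ are weights. Note that $\ell_j\ge L_j$ on $S_j$. The weight $\ell_j$ will be the loss in the $j$th chart, and $A_j\chi_j$ the gain. Lastly, put
$$v(x,\zeta,\tau)=\log^+\bigl(|\zeta|e^{\ell(x)+2}\bigr)+\log^+|\tau| .$$
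The variable $\tau$ will produce the contraction, and $\zeta$ the Runge theorem.

**Proposition 4.2.** *There is a tame function $\varphi\ge\rho+w^*$ such that the following hold for all $w\prec w^*$.*

(a) *$\varphi+w$ and all $\log D_m+\varphi+w$ are psh.*

(b) *Let $x\in S_j$ and $R=5\Lambda e^{w^*(x)-\varphi(x)}$. Then $R\le r_j$, and the ball of radius $R$ about any $(x,\zeta,\tau)$ lies in $U_j\times\mathbb C^2$. On this ball $\varphi+w+v$ differs by at most $1$ from its value at the center.*

*Proof.* Every positive continuous function $\kappa_0$ on $[0,\infty)$ has a positive minorant $\kappa$ that is decreasing, log-concave, and $1$-Lipschitz. To see this, take $\vartheta\ge-\log\kappa_0$ convex and strictly increasing, and define $\kappa(t)$ by $\kappa=e^{-\vartheta(t+\kappa)}$. Then $\kappa$ decreases and $t+\kappa$ increases. The subgraph $\{(t,s):s+\vartheta(t+e^s)\le0\}$ of $\log\kappa$ is convex.

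Put $\varphi=\varphi_0+p(w^*)-2\log\kappa(\rho)$. Then (a) holds, and $\varphi\ge\rho+w^*$ if $\kappa_0$ is small enough.

For $x\in S_j$ we have $R=O(\kappa(\rho(x))^2)$, where the constants depend only on $j$. So, if $\kappa(\rho(x))$ is small, the ball in (b) lies in the chart, and $\log\kappa(\rho)$ varies on it by $O(\kappa(\rho(x)))$. The remaining part $\varphi_0+p(w^*)+w+v$ is Lipschitz on $U_j\times\mathbb C^2$, uniformly in $w$. Thus (b) holds on $S_j$ once $\kappa_0(\rho)$ is smaller there than a constant depending on $j$. By Proposition 3.2(c) one $\kappa_0$ meets all these requirements. ∎

Define
$$\Psi_m=\log D_m+\varphi,\qquad\Phi_m(x,\zeta)=\Psi_m(x)+v(x,\zeta,0).$$
The $\Psi_m$ are tame and decrease to $-\infty$. They satisfy $\Psi_{m+1}\ge\Psi_m-\log2$ and $\Psi_m\ge\rho+w^*-m$.

**Theorem 4.3.** *For each $m$ there are $C$ and $n_0$ with the following property. Let $n\ge n_0$ be an integer, and $f$ a cocycle on $\{\Phi_m<0\}$, with values in any Banach space, such that $\|f_{\alpha\beta}\|\le e^{n\Phi_m}$. Then $f=\delta g$ on $\{\Phi_m+\ell<0\}$, where $\|g_\alpha\|\le Ce^{n(\Phi_m+\ell)}$.*

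*Proof.* For a function $w$ on $N$ let $\Omega(w)=\{\Psi_m+v+w<0\}\subset N\times\mathbb C^2$. The constants in this proof may depend on $m$.

*Step 1: solving in one chart.* Suppose that $w\prec w^*$ and $w+\ell\prec w^*$. By Proposition 4.2(a) the function $\Psi_m+v+w$ is psh, so $G=\Omega(w)\cap(U_j\times\mathbb C^2)$ is pseudoconvex. It is also bounded. Let $G'=\Omega(w+\ell_j)\cap(S_j\times\mathbb C^2)$.

Take $y=(x,\zeta,\tau)\in G'$ and put $D=D_m(x)$. Then $5\Lambda D\le R$ in the notation of Proposition 4.2(b). On the ball $B(y,5\Lambda D)$, therefore, $\Psi_m+v+w$ exceeds its value at $y$ by at most
$$\log(1+5\Lambda\Gamma_j)+1<\ell_j(x).$$
This ball thus lies in $G$, and $r(y)\ge5\Lambda D$ if we take $r_0=r_j$.

Let $P$ be the operator of (2.1) for $E_j^m$, extended by the identity on $\mathbb C^2$. Then $\|y-Py\|\le\Lambda D$, whence
$$r(Py)\ge4\Lambda D\ge\max(2^{-m},4\|y-Py\|).$$
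By Proposition 4.1, a bounded cocycle $f$ on $\Omega(w)$ equals $\delta g$ on $G'$, with $\|g\|_\infty\le C\|f\|_\infty$.

*Step 2: one bump.* Keep $g_\alpha$ if $\alpha$ touches $K_j$, and replace it by $0$ otherwise. This gives a cochain $g$ on all of $\Omega(w+\ell_j)$.

The cocycle $f-\delta g$ extends to $\Omega(w+\ell_j-A_j\chi_j)$ with the same norm. Indeed, if $\alpha$ and $\beta$ both touch $K_j$, its $\alpha\beta$ component vanishes, and we extend it by zero. Otherwise $\chi_j=0$ on $V_\alpha\cap V_\beta$, and there is nothing to extend. The same alternative for triples shows that the extension is a cocycle.

*Step 3: all bumps.* Apply Steps 1 and 2 for $j=1,\dots,J$ in turn, with $w=w_{j-1}$, where
$$w_j=\sum_{i\le j}(\ell_i-A_i\chi_i).$$
These weights satisfy the hypotheses of Step 1, and every domain that occurs contains $\Omega(\ell)$.

The projection of $\Omega(-1)$ to $N$ lies in some $N_k$. Take $J$ so large that $K_j$ misses $N_k$ for $j>J$. At a point of $N_k$ some $\chi_j\ge1$, so $w_J\le\ell-A_j\le-1$ there. Hence $\Omega(w_J)\supset\Omega(-1)$.

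We conclude that every bounded cocycle $f$ on $\Omega(0)$ can be written as
$$f=f^++\delta g\ \text{ on }\Omega(\ell),\qquad\|f^+\|_\infty,\ \|g\|_\infty\le C\|f\|_\infty,\tag{4.1}$$
where $f^+$ is a cocycle on the larger set $\Omega(-1)$.

*Step 4: contraction.* Let $f$ be as in the theorem. Since
$$\Omega(w)=\{\Phi_m+w<0,\ |\tau|<e^{-\Phi_m-w}\},$$
the cocycle $\tau^nf$ has norm at most $1$ on $\Omega(0)$. Apply (4.1) to it and take the coefficients of $\tau^n$. By Cauchy's estimates, $f=f'+\delta g'$ on $\{\Phi_m+\ell<0\}$, where $f'$ is a cocycle on all of $\{\Phi_m<0\}$, and
$$\|f'_{\alpha\beta}\|\le Ce^{-n}e^{n\Phi_m},\qquad\|g'_\alpha\|\le Ce^{n(\Phi_m+\ell)}.$$
Here $C$ does not depend on $n$. If $Ce^{-n}\le1/2$, we repeat the argument with $f'$, and so on. Summing the resulting geometric series proves Theorem 4.3. ∎

Consider the two increasing sequences of open sets
$$\Omega_m=\{\Psi_m+\ell+1<0\}\ \supset\ \Omega'_m=\{\Psi_m+2\ell+3<0\}.$$
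Both exhaust $N$, and each of these sets lies in some $N_k$.

**Proposition 4.4.** *A bounded holomorphic map $f$ from $\Omega_m$ to a Banach space can be approximated, uniformly on $\Omega'_m$, by maps holomorphic on $N$.*

*Proof.* For $\alpha=(a,b)$ put $f_\alpha=f(x)/(1-\zeta)$ if $|b-1|<1/4$, and $f_\alpha=0$ otherwise. This makes sense on $V_\alpha\cap\{\Phi_m<0\}$, because $\Phi_m<0$ and $|\zeta|>5/8$ imply $x\in\Omega_m$.

The differences $f_\alpha-f_\beta$ are holomorphic and bounded by $8\sup\|f\|$. As $\Phi_m$ is bounded below, Theorem 4.3 gives bounded $g_\alpha$ with the same differences. Thus $F=(1-\zeta)(f_\alpha-g_\alpha)$ is a bounded holomorphic map on
$$\{\Phi_m+\ell<0\}=\{\Psi_m+\ell<0,\ |\zeta|<e^{-\Psi_m-2\ell-2}\},$$
and $F(x,1)=f(x)$ where the left side is defined.

The radii of these discs are bounded below, and they exceed $e$ over $\Omega'_m$. Hence the Taylor polynomials of $F$ in $\zeta$, evaluated at $\zeta=1$, are bounded and holomorphic on $\{\Psi_m+\ell<0\}\supset\Omega_{m+1}$. They converge to $f$ uniformly on $\Omega'_m$. Repeating this for $m+1,m+2,\dots$ with summable errors, we obtain the required map in the limit. ∎

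## 5. THE PROOF OF THEOREM 3.1.

In this section we build global maps that peak on the sets $K_j$ and remember the charts there, and we assemble them into an embedding.

If $X$ is a Hilbert space, let $Z=\ell_2$ and let $\otimes$ be the Hilbert tensor product. Otherwise let $Z=C[0,1]$ and let $\otimes$ be the completed injective tensor product. In both cases $\|u\otimes u'\|=\|u\|\|u'\|$, and $\lambda\in Z^*$ induces an operator $\lambda\otimes1:Z\otimes X\to X$ of norm $\|\lambda\|$. Every separable Hilbert space, respectively Banach space, embeds isometrically in $Z$.

Let $J_m$ be the finite set of those $j$ for which $S_j$ meets $\{\Psi_m<0\}$.

**Proposition 5.1.** *Given $m\ge1$ and $0<\varepsilon<1$, there are an integer $n\ge m$ and holomorphic maps $F_j:N\to Z$ and $G_j:N\to Z\otimes X$, $j\in J_m$, such that the following hold on $\Omega'_m$, with $Q=e^{n(\Psi_m+\ell+1)}$.*

(a) *$\|F_j\|\le\varepsilon Q$ off $K_j$, while $\|F_j\|\ge e^{n(\Psi_m+2\ell+5)}\ge Q$ where $\chi_j\ge1$.*

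(b) *$H_j=G_j-F_j\otimes z_j$ satisfies $\|H_j\|\le\varepsilon Q$ on $K_j$. At the points of $K_j$ where $\Psi_m+2\ell+4<0$ we also have $\|dH_j\|\le\varepsilon Q$ in the chart $z_j$.*

(c) *$\|F_j\|+\|G_j\|\le\varepsilon$ where $\Psi_m+w^*+3<0$.*

*Proof.* Fix $j\in J_m$, and take $P$ from (2.1) for $E_j^m$. The function $u=\varphi+A_j\chi_j$ is psh. For $x\in S_j\cap\{\Psi_m<0\}$, Proposition 4.2(b) shows that $Px$ has distance at least $2^{-m}$ from the complement of $U_j$, and that $|u(Px)-u(x)|\le1$. In particular these points $Px$ lie in a compact subset of $U_j\cap PX$.

Take $\nu$ and $g$ from Theorem 2.1(b) for $u$ and this compact set. For $n$ divisible by $\nu$ put
$$h=e^{-2n}\,\xi_{jm}^{\otimes n}\otimes(g\circ P)^{\otimes n/\nu},$$
regarded as a map into $Z$. By Proposition 3.3(c),
$$\Psi_m+A_j\chi_j-4-\log C_j\ \le\ \tfrac1n\log\|h\|\ \le\ \Psi_m+A_j\chi_j\tag{5.1}$$
on $S_j\cap\{\Psi_m<0\}$. Where $\chi_j\ge1$, the left side is at least $\Psi_m+2\ell+6$.

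Put $f_\alpha=(h,h\otimes z_j)$ if $\alpha$ touches $K_j$, and $f_\alpha=0$ otherwise. The differences $f_\alpha-f_\beta$ can be nonzero only where $\chi_j=0$, so they are bounded by $2e^{n\Psi_m}\le2e^{n\Phi_m}$. For large $n$, Theorem 4.3 provides $g_\alpha$ with the same differences.

At $\zeta=0$ the $f_\alpha-g_\alpha$ define a bounded holomorphic map on $\{\Psi_m+\ell<0\}$. By Proposition 4.4 we can approximate it within $e^{-mn}\le e^{n\Psi_m}$ on $\Omega'_m$ by a map $(F_j,G_j)$ holomorphic on $N$. With $C$ independent of $n$,
$$\|(F_j,G_j)-1_{K_j}\cdot(h,h\otimes z_j)\|\le Ce^{n(\Psi_m+\ell)}\quad\text{on }\Omega'_m.\tag{5.2}$$
For large $n$, (5.1) and (5.2) give (a) and (c). Moreover, (5.2) gives $\|H_j\|\le2Ce^{n(\Psi_m+\ell)}$ on $S_j\cap\Omega'_m$.

Each point in the second part of (b) is the center of a ball in $S_j\cap\Omega'_m$ on which $\Psi_m+\ell$ varies by at most $1/2$. Its radius can be taken to depend only on $j$ and $m$. Cauchy's estimate then gives $\|dH_j\|\le C'e^{-n/2}Q$ at that point. As $J_m$ is finite, one large and sufficiently divisible $n$ serves for all $j$. ∎

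*Proof of Theorem 3.1.* For each $m\ge1$ apply Proposition 5.1 with $\varepsilon_m=2^{-m}/(1+\#J_m)$, and call the results $F_{mj}$, $G_{mj}$, $H_{mj}$, $Q_m$. Let
$$\iota=(F_{mj},G_{mj})_{m,j}:N\to Y,$$
where $Y$ is the $\ell_2$-sum of the target spaces. By (c), $\iota$ is well defined and holomorphic.

The space $Y$ is a Hilbert space if $X$ is. In any case it is separable with the bounded approximation property, hence complemented in a space with a Schauder basis. It remains to show that $\iota$ is injective and proper, and that its differential is left invertible.

*Injectivity.* Let $\iota(x)=\iota(y)$. Both points lie in $\Omega'_m$ for large $m$. After interchanging them if necessary, $Q_m(y)\le Q_m(x)$ for infinitely many such $m$. Choose $j$ with $\chi_j(x)\ge1$. For these $m$,
$$\|F_{mj}(y)\|=\|F_{mj}(x)\|\ge Q_m(x)\ge Q_m(y),$$
so $y\in K_j$ by (a). Then (b) gives $\|F_{mj}(x)\otimes(z_j(x)-z_j(y))\|\le2\varepsilon_mQ_m(x)$. Hence $\|z_j(x)-z_j(y)\|\le2\varepsilon_m$, and $x=y$.

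*Properness.* Suppose that $\iota(x_\nu)$ converges. On $\Omega'_m\setminus\Omega'_{m-1}$ we have $\Psi_m+2\ell+3\ge-\log2$, so $\|\iota\|\ge e^m$ there by (a). Hence all $x_\nu$ lie in one $\Omega'_{m_0}$. After passing to a subsequence, $\chi_j(x_\nu)\ge1$ for a fixed $j$.

Let $m\ge m_0$. Then $F_{mj}(x_\nu)\to F$ and $G_{mj}(x_\nu)\to G$, and $F\ne0$ because $Q_m$ is bounded below. By (a) and (b),
$$\limsup_\nu\|G-F\otimes z_j(x_\nu)\|\le\varepsilon_m\|F\|.$$
So $\limsup_{\mu,\nu}\|z_j(x_\mu)-z_j(x_\nu)\|\le2\varepsilon_m$ for all $m\ge m_0$. Thus $z_j(x_\nu)$ is a Cauchy sequence, and $x_\nu$ converges because $K_j\Subset U_j$.

*The differential.* Given $x$, choose $j$ with $\chi_j(x)\ge1$, and $m$ with $\Psi_m(x)+2\ell(x)+4<0$. Take $\lambda\in Z^*$ with $\lambda F_{mj}(x)=1$ and $\|\lambda\|\le1/Q_m(x)$. If $(F,G)$ denotes the $(m,j)$ component of a vector of $Y$, let $T:Y\to X$ send that vector to $(\lambda\otimes1)G-\lambda(F)z_j(x)$. In the chart $z_j$,
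$$T\,d\iota(x)=1+(\lambda\otimes1)\,dH_{mj}(x).$$
By (b) this is within $\varepsilon_m<1$ of the identity, hence invertible. This finishes the proof of Theorem 3.1. ∎

## 6. THE PROOF OF THEOREM 1.2.

In this section we turn psh domination into a Levi exhaustion. The first proposition is our substitute for smooth bump functions, which $X$ may lack.

**Proposition 6.1.** *Let $M_0\subset M$ be the union of a family of coordinate balls, each given with a norming set. There are members $z_i:W_i\to X$ of the family, sets $T_i$ covering $M_0$, numbers $\delta_i>0$ with $O_i=\{d(\cdot,T_i)<2\delta_i\}\Subset W_i$, $i\ge1$, and an open covering $\mathfrak B$ of $M_0$ with the following property.*

*If $L$ is covered by finitely many members of $\mathfrak B$, then $L$ meets only finitely many $O_i$. For each $i$ there is a Lipschitz function $\theta_i:L\to[0,1]$ that equals $1$ on $L\cap T_i$ and vanishes where $d(\cdot,T_i)\ge\delta_i$. On $L\cap O_i$ it has the form $\beta(\lambda_1z_i,\dots,\lambda_sz_i)$, with $\beta\in C_c^\infty(\mathbb C^s,[0,1])$ and $\lambda_1,\dots,\lambda_s$ in the norming set of $W_i$.*

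*Proof.* Cover $M_0$ by open sets $W_i'\Subset W_i$, $i\ge1$, and put $T_i=W_i'\setminus\bigcup_{l<i}W'_l$. If the $\delta_i$ are small and tend to $0$, then $O_i\Subset W_i$, and the $O_i$ are locally finite in $M_0$.

Let $\|\cdot\|_i$ be the norm defined by the norming set of $W_i$. Choose $\eta_i>0$ such that $d(x,y)\ge\delta_i$ implies $\|z_i(x)-z_i(y)\|_i>3\eta_i$. Let $\mathfrak B$ consist of the open sets $B\subset M_0$ that meet only finitely many $O_i$, and for which each $z_i(B\cap O_i)$ has $\|\cdot\|_i$-diameter at most $\eta_i$.

Let $x\in L\cap T_i$, and let $y\in L\cap O_i$ satisfy $d(y,T_i)\ge\delta_i$. Some $\lambda$ in the norming set separates $z_i(x)$ and $z_i(y)$ by more than $3\eta_i$. The same $\lambda$ separates by more than $\eta_i$ all such pairs that lie in the same two members of $\mathfrak B$. So finitely many functionals separate all such pairs by $\eta_i$, and a suitable $\beta$ exists. ∎

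**Proposition 6.2.** *Suppose that $M$ satisfies Theorem* 1.2(b), *and let $\mathfrak U$ be an open covering of $M$. Then $M$ has a Levi exhaustion each of whose sublevel sets is covered by finitely many members of $\mathfrak U$.*

*Proof.* Let $\sigma$ be strictly psh. Apply Proposition 6.1 to coordinate balls and norming sets as in the definition of strict plurisubharmonicity, taken so small that $\sigma$ is Lipschitz on each ball. Let $B_1,B_2,\dots$ be an open covering that refines both $\mathfrak B$ and $\mathfrak U$.

Take a continuous psh majorant $\rho_0$ of $x\mapsto\min\{l:x\in B_l\}$, and put $M_k=\{\rho_0<k\}$. Proposition 6.1 applies to $L=M_k$, and $C\sigma+\theta_i$ is psh on $M_k$ for large $C$. The remaining task is to replace $\rho_0$ by a function that satisfies (L1).

Fix $k$, and consider the finitely many $i$ for which $O_i$ meets $M_{k+2}$. For $\varepsilon>0$ small and $n>0$ put $H=\varepsilon e^{-n(\rho_0-k)^+}$, and
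$$s(x)=\inf_{y\in M}\max(d(x,y),H(y)),\qquad s_i(x)=\inf_{y\in W_i}\max(\|z_i(x)-z_i(y)\|,H(y)).$$
These functions are Lipschitz and at most $\varepsilon$. On $O_i$ the ratio $s_i/s$ lies between positive constants independent of $\varepsilon$ and $n$.

Identify $W_i$ with its image. The maximum principle for $-\log H$ shows that, for $x\in O_i$, the number $s_i(x)$ is the radius of the largest ball $\{x\}\times B(0,t)$ inside the pseudoconvex set
$$\{(x,u):x,\,x+u\in W_i,\ \|u\|<H(x+u)\}.$$
Hence $-\log s_i$ is psh on $O_i$.

Take the $\theta_i$ for $L=M_{k+2}$. For large $A$, and then large $A'$, gluing shows that
$$g=A'\sigma+\max\{\log(\varepsilon/s_i)+A\theta_i:x\in O_i\}$$
is psh on $M_{k+2}$. Moreover $|g-\log(\varepsilon/s)|\le C$, with $C$ independent of $\varepsilon$ and $n$. Take $n=2C+1$, write $\varepsilon_k$ for $\varepsilon$, and put
$$g_k=g-C,\qquad L_k=\{x\in M_{k+2}:g_k<1\},\qquad\varepsilon_k'=\varepsilon_ke^{-n}.$$
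Then the following hold.

1. If the $\varepsilon_k$-ball about $x$ lies in $M_k$, then $s(x)=\varepsilon_k$, and so $g_k(x)\le0$.
2. If $x\in L_k$, then $s(x)>\varepsilon'_k$, and so the $\varepsilon'_k$-ball about $x$ lies in $M_{k+1}$.
3. On a set at positive distance from $M\setminus M_{k+2}$ the function $s$ is bounded below, and so $g_k$ is bounded and Lipschitz.

Choose the $\varepsilon_k$ successively with $\varepsilon_{k+1}\le\varepsilon'_k/2$. Then $g_{k+1}\le0$ on a uniform neighborhood of $L_k$, the $L_k$ increase to $M$, and $g_k$ is bounded and Lipschitz on $L_{k+1}$. Choose $c_k\ge k$ with $c_{k+1}>2\sup_{L_{k+1}}c_kg_k^+$, and define
$$\rho(x)=\max\{c_kg_k^+(x):x\in L_{k+1}\}.$$

On $L_k$ the terms of index greater than $k$ vanish. Near $\partial L_{k+1}$, where $g_{k+1}=1$, the $k$th term is dominated by the next one. So $\rho$ is psh, and on each $L_k$ it is bounded with bounded local Lipschitz constants. Also $\{\rho<k\}\subset L_k\subset M_{k+1}$. This gives (L1) and the covering property, and (L2) holds with $q=C\sigma$ for large $C$. ∎

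*Proof of Theorem 1.2.* Proposition 6.2 and Theorem 3.1 show that (b) implies (c). Clearly (c) implies (a).

Assume (a), so that $M$ is a closed split submanifold of a separable Banach space $Y\subset C[0,1]$. Extending functions by zero off $M$ and applying Theorem 2.1(c), we see that psh domination is possible in $M$.

Cover $M$ by countably many charts that are restrictions of bounded linear maps $z_n:Y\to X$ of norm at most $1$, and let $(\lambda_i)$ be a norming sequence in $X^*$. Then $\sum_{n,i}2^{-n-i}|\lambda_iz_n|^2$ is strictly psh on $M$. Thus (b) holds, and Theorem 1.2 is proved. ∎

## 7. THE PROOF OF THEOREM 1.1.

In this section $X$ is a Hilbert space. The main task is to get a Levi exhaustion from condition (c), which contains no finiteness assumption.

To see that (b) implies (a), note that a $C^2$ function as in (b) is strictly psh, and apply Proposition 6.2 and Theorem 3.1. That (a) implies (b) follows from Theorem 2.1(c), with $\sigma=\|\cdot\|^2$.

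To see that (a) implies (c), give $M\subset\ell_2$ the induced metric. Each point has a neighborhood at all of whose points $\sigma=\|\cdot\|^2$ admits charts as in (c) with one and the same $r$: use translates of the orthogonal projection onto a tangent space. Let $\rho$ be given by Proposition 6.2 for the covering by these neighborhoods. By (L1), $\rho+\sigma$ satisfies (c).

It remains to prove that (c) implies (a).

*Normalization.* Let $r(k)\le1$ be the radii in (c). Take a smooth $\kappa>0$ with $\kappa(t),|\kappa'(t)|\le r(k)/100$ for $t\ge k-2$. Divide the lengths of tangent vectors by $\kappa(\rho)$, and the chart $z_a$ by $\kappa(\rho(a))$. On the unit ball of the new chart, $\kappa(\rho)$ stays within one percent of $\kappa(\rho(a))$. So the new metric is within a factor $3$ of the flat one there.

Hence $W_a=\{\|z_a\|<1/20\}$ is a $3$-bi-Lipschitz coordinate ball. It contains the $d$-ball $B(a,10\delta)$, where $\delta=10^{-3}$. After composing $\rho$ with a rapidly increasing convex function, we may assume that $\rho-\|z_a\|^2$ is psh on $W_a$ for all $a$. The function $\rho$ satisfies (L1).

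*Gauges.* Choose nonempty finite sets $A_0\subset A_1\subset\cdots$ in $M$, with dense union, as follows. For $b\in A_l$ let $E_b^l$ be the span of $z_b(A_l\cap W_b)$. Require $A_{l+1}$ to contain a $2^{-l}$-net of each of the totally bounded sets $W_b\cap z_b^{-1}(E_b^l)$. Put $d_l=\min(\delta,d(\cdot,A_l))$.

For $a\in M$ define a function $e_{al}$ on $B(a,\delta)$. If $d(a,A_l)\ge2\delta$, let $e_{al}=\delta$. Otherwise pick $b\in A_l$ with $d(a,b)<2\delta$, and let $e_{al}=\operatorname{dist}(z_b,E_b^l)$. In both cases $e_{al}$ is $3$-Lipschitz, its logarithm is psh, and
$$e_{al}\le9d_l,\qquad d_{l+1}\le3e_{al}+2^{-l}.$$
In the second case these inequalities hold because a point of $A_l$ nearest to $x\in B(a,\delta)$ lies in $W_b$, and because the orthogonal projection onto $E_b^l$ preserves the ball $z_b(W_b)$. Consequently
$$\Delta_m=\max\Bigl(2^{-m},\max_{l\le m}2^{l-m}d_l\Bigr)\quad\text{and}\quad\Delta_{am}=\max\Bigl(2^{-m},\max_{l\le m}2^{l-m}e_{al}\Bigr)$$
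are within a factor $9$ of each other. Also $\Delta_m\to0$ pointwise. Put
$$\psi_m(x)=C\rho(x)+\sup_{a\in B(x,\delta)}\bigl(\log\Delta_{am}(x)-C\|z_a(x)\|^2\bigr).$$

For a large absolute constant $C$, the terms with $d(a,x)\ge\delta/3$ are smaller than the term $a=x$. So the supremum can locally be taken over a fixed family, and $\psi_m$ is psh. The functions $e^{\psi_m-C\rho}$ are within a factor $9$ of $\Delta_m$, and they have a common Lipschitz constant. With $c=\log(\delta/9)$, the inequality $\psi_m(x)<c$ implies $d(x,A_m)<\delta$.

*The exhaustion.* The functions $u_m=\max(c-1,\sup_{n\ge m}\psi_n)$ are psh, tame for $\rho$, and decreasing in $m$. Near any given point they equal $c-1$ for large $m$. Hence
$$\rho'=\rho+\sum_{m\ge1}m^2(m+1)\,(u_m-c+1/m)^+$$
is a locally finite sum of psh functions.

On $\{\rho'<m\}$ we have $u_m<c-1/(m+1)$. Therefore all terms of index at least $m+2$ vanish on a uniform neighborhood of this set, which gives (L1) for $\rho'$.

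The same inequality shows that $\{\rho'<m\}$ is covered by the finitely many balls $B(b,\delta)$, $b\in A_m$. So (L2) holds with smooth cutoffs $\theta_b=\beta(\|z_b\|^2)$, and with $q$ a multiple of $\rho$. An application of Theorem 3.1 ends the proof of Theorem 1.1. ∎

## 8. THE PROOF OF THEOREM 1.3.

In this section we construct a tube with a Levi exhaustion around a real analytic manifold $M$.

Let $M'$ be a given neighborhood of $M$ in a complexification; see Theorem 2.1(e). We may take $M'$ separable. It is modelled on $X=X_0+iX_0$, and it now serves as the ambient manifold of §§2–3. Put $h=d(\cdot,M)$.

Each point of $M$ is the center of a coordinate ball $z$ in which $M=\{\operatorname{Im}z=0\}$ and $\|\operatorname{Im}z\|$ is comparable to $h$. Call these the *large* balls, and let $M_0$ be their union. Choose an open covering $\mathfrak U$ of $M_0$ such that each member, together with all the members that meet it, lies in one large ball.

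Apply Proposition 6.1 to those sub-balls of large balls that lie in members of $\mathfrak U$. As the norming set use the unit ball of $X_0^*$, extended complex linearly. We obtain $z_i,W_i,T_i,\delta_i,O_i$, and $\mathfrak B$.

*Step 1: a preliminary exhaustion.* Cover $M$ by small balls $B_n=\{\|f_n\|<1\}$, $n\ge1$. Here $f_n$ is a real affine rescaling of the chart of a large ball, and $B_n\Subset$ that ball. We require that $B_n$ lie in a member of $\mathfrak B$, and that $f_n$ be defined on every $W_i$ that meets $B_n$. The choice of $\mathfrak U$ makes this possible.

Let $\beta_k$ be smooth and nondecreasing, with $\beta_k(t)=0$ for $t\le1-\frac1k$ and $\beta_k(t)=1$ for $t\ge1-\frac1{k+1}$. On $\Omega=\bigcup B_n$ put
$$\rho_0=\sum_{k\ge1}\ \prod_{n\le k}\beta_k(\|f_n\|),$$
where the $n$th factor means $1$ off $B_n$.

Where the $l$th term is less than $1$, all later terms vanish. The terms of index at least $l+2$ vanish on a uniform neighborhood of that set. So $\rho_0$ satisfies (L1), although it need not be psh. The set $\{\rho_0<k\}$ lies in $B_1\cup\dots\cup B_k$, and on it $\rho_0$ is the sum of its first $k$ terms.

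For $k\ge1$, and for the finitely many $i$ such that $O_i$ meets $L=\{\rho_0<k+1\}$, put
$$T_{ik}=T_i\cap\{k-1\le\rho_0\le k\},\qquad K_{ik}=\{d(\cdot,T_i)\le\delta_i,\ k-2\le\rho_0\le k\},$$
$$O_{ik}=O_i\cap\{k-3<\rho_0<k+1\},\qquad b_{ik}=\theta_i\,\gamma_k(\rho_0).$$
Here $\theta_i$ is the function of Proposition 6.1 for $L$, and $\gamma_k$ is smooth and nondecreasing, equal to $0$ up to $k-2$ and to $1$ from $k-1$ on.

The $T_{ik}$ cover $\Omega$, and $b_{ik}=1$ on $T_{ik}$. The set $O_{ik}$ contains a uniform neighborhood of $K_{ik}$. Moreover,
$$\text{on }O_{ik}\setminus K_{ik}\text{ either }b_{ik}=0\text{ or }\rho_0>k.\tag{8.1}$$

*Step 2: psh approximations.* On $O_{ik}$ we can write
$$b_{ik}=\Gamma(\|f_{n_1}\|,\dots,\|f_{n_p}\|,\lambda_1z_i,\dots,\lambda_sz_i),$$
where $\Gamma$ is smooth with bounded derivatives and is nondecreasing in its first $p$ variables. For $\mu_1,\dots,\mu_p$ in the unit ball of $X_0^*$ let
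$$\Pi_\mu=(\mu_1f_{n_1},\dots,\mu_pf_{n_p},\lambda_1z_i,\dots,\lambda_sz_i).$$
These holomorphic maps have a common bound and a common Lipschitz constant, and $|\operatorname{Im}\Pi_\mu|=O(h)$ uniformly in $\mu$.

For large $C$ the function $\Gamma(\operatorname{Re}w)+C|\operatorname{Im}w|^2$ is psh on $\mathbb C^{p+s}$. Hence
$$\tilde b_{ik}=\sup_\mu\bigl(\Gamma(\operatorname{Re}\Pi_\mu)+C|\operatorname{Im}\Pi_\mu|^2\bigr)$$
is psh and Lipschitz on $O_{ik}$. By the monotonicity of $\Gamma$, $\tilde b_{ik}=b_{ik}+O(h)$. Choose $C_k\ge1$ such that on all $O_{ik}$
$$h/C_k\le\|\operatorname{Im}z_i\|\le C_kh,\qquad|\tilde b_{ik}-b_{ik}|\le C_kh.$$

*Step 3: the tube.* Let $\eta'_k=1/(2C_k^2)$. With $\eta_k>0$ still to be chosen, put
$$e_{ik}=\|\operatorname{Im}z_i\|+\eta'_k(\tilde b_{ik}-1)-\eta_k,$$
$$N=\{x\in\Omega:e_{ik}(x)<0\text{ whenever }x\in K_{ik}\}.$$
The $e_{ik}$ are psh, and $N$ is an open neighborhood of $M$. On $N\cap T_{ik}$ the inequality $e_{ik}<0$ gives $h<2C_k\eta_k$.

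Every point of $O_{ik}$ lies in some $T_{i'k'}$ with $|k'-k|\le2$, and $k'=k+1$ if $\rho_0>k$. We can therefore choose the $\eta_k$ successively so small that on $N\cap O_{ik}$
$$2C_kh\le\eta'_k,\qquad kC_kh\le\tfrac1{10},\qquad\text{and}\quad2C_kh\le\eta_k/2\ \text{ where }\rho_0>k.\tag{8.2}$$

Now $e_{ik}\le2C_kh+\eta'_k(b_{ik}-1)-\eta_k$. By (8.1) and (8.2), $e_{ik}\le-\eta_k/2$ on $N\cap O_{ik}\setminus K_{ik}$. Hence
$$\omega_{ik}=\log^+\frac{\eta_k}{-2e_{ik}}$$
extends by zero from $N\cap O_{ik}$ to a psh function on $N$.

*Step 4: the Levi exhaustion.* On $N$ put $\rho_1(x)=\max\{k\tilde b_{ik}(x):x\in O_{ik}\}$. By (8.2), $k\tilde b_{ik}$ is within $1/10$ of $kb_{ik}$. So (8.1) shows that at a point of $O_{ik}\setminus K_{ik}$ the term $k\tilde b_{ik}$ is smaller, by at least $4/5$, than the term of any $T_{i'k'}$ containing that point. By gluing, $\rho_1$ is psh. It is positive, and $\rho_1\ge\rho_0-1/10$. We claim that
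$$\rho=\rho_1+\sum_{i,k}\omega_{ik}$$
is a Levi exhaustion of $N$.

If $\rho(x)<l$, then $\rho_0(x)<l+1$, and $e_{ik}(x)\le-\eta_ke^{-l}/2$ whenever $x\in O_{ik}$. Only finitely many $O_{ik}$ meet $\{\rho_0<l+2\}$, and the $e_{ik}$ are Lipschitz. So on a uniform neighborhood of $\{\rho<l\}$ in $M'$ we have $\rho_0<l+2$, and $e_{ik}\le-\eta_ke^{-l}/4$ at the points of $K_{ik}$. This neighborhood lies in $N$, and on it $\rho$ and $\rho_1$ are bounded with bounded local Lipschitz constants. This proves (L1).

The functions $(2k\tilde b_{ik}-2\rho_1+1)^+$ vanish off $K_{ik}\Subset W_i$, and we extend them by zero. Their maximum is $1$, and each becomes psh on adding $q=2\rho_1$. This proves (L2).

*Conclusion.* Theorem 3.1 gives (a). Since $M$ is a closed split real analytic submanifold of $N$, restricting the embedding of $N$ gives (b).

To prove (c), extend the transition functions of $E\otimes\mathbb C$ holomorphically, as in [S]. By paracompactness they define a holomorphic Banach vector bundle $E'$ on a neighborhood of $M$, and $\mathcal O^{E'}|M\cong\mathcal A^E\oplus\mathcal A^E$. By [Go, II.4.11], $H^q(M,\mathcal O^{E'}|M)$ is the direct limit of the groups $H^q(N,\mathcal O^{E'})$ over the open neighborhoods $N$ of $M$. These vanish for the tubes just constructed, by Theorem 2.1(d). This finishes the proof of Theorem 1.3. ∎

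## 9. APPLICATIONS AND REMARKS.

In this section we illustrate the criteria and record some consequences.

**Theorem 9.1.** *The following manifolds are biholomorphic to closed submanifolds of $\ell_2$. In particular, all holomorphic Banach vector bundles over them are acyclic.*

(a) *Any separable pseudoconvex Riemann domain $\pi:M\to\ell_2$.*

(b) *The complex Lie group $\ell_2/\Gamma$, for any discrete subgroup $\Gamma$ of the real $\ell_2$.*

*Proof.* In both cases Theorem 1.1(c) holds for the flat metric. In (a) take $\rho=\|\pi\|^2+\log^+(1/\delta)$, where $\delta$ is the boundary distance. In (b) take $\rho=\|\operatorname{Im}z\|^2$. Acyclicity follows from Theorem 2.1(d). ∎

The embedding in (b) cannot in general be made of exponentials, since the real quotient group may have no nontrivial continuous character [Ba].

**Theorem 9.2.** *Let $M$ be modelled on a Banach space with the bounded approximation property.*

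(a) *If $M$ is real analytic, then its real analytic de Rham groups are isomorphic to $H^q(M,\mathbb R)$.*

(b) *If $M$ is complex, then the real analytic Dolbeault isomorphism of* [PS, §2] *holds over $M$.*

*Proof.* By [PS, Thm. 5.1(a)] and the remark following it, both statements are consequences of Theorem 1.3(c). ∎

Finally, consider Patyi's axioms [P3] for a manifold whose model has the bounded approximation property. His axioms (iii) and (iv) provide holomorphic maps $g_n:M\to X$ that restrict to an atlas and are bounded on the members of one open covering. For a norming sequence $(\lambda_i)$ and rapidly decreasing $c_n>0$, the function $\sum_{n,i}c_n2^{-i}|\lambda_ig_n|^2$ is then strictly psh. By Theorem 1.2, his axiom (i) of holomorphic domination can thus be replaced by psh domination, as he suggested, and the separation axiom (ii) can be omitted.
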